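\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Khr}{\overline{\mathit{Kh}}}
\newcommand{\hfk}{\widehat{\mathit{HFK}}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\CC}{\mathit{CC}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}

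\title{Knots with five-dimensional Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a knot whose reduced Khovanov homology over some field is five-dimensional must be the figure eight, a cinquefoil, or, up to mirroring, a genus-3 instanton L-space knot with the Khovanov homology of $T(3,4)$. This completes the classification of such knots of determinant 5, and extends it to all fields. The main ingredient is a new relation between the Lee and $E(-1)$ deformations of Khovanov homology, valid for every knot.
\end{abstract}

\maketitle

\section{Introduction}

Reduced Khovanov homology has dimension one only for the unknot \cite{km}, and dimension three only for the trefoils \cite{bs-trefoil}. In dimension five the known examples are the figure eight, the cinquefoils $T(\pm2,5)$, and the torus knots $T(\pm3,4)$. The figure eight and the cinquefoils can be recognized once the gradings are specified \cite{bdlls,bhs,frw}. Baldwin and Sivek \cite[Theorem~1.7]{bs} went further, proving that any other knot with $\dim\Khr(K;\Z/2\Z)=5$ and $\det(K)=5$ would be, up to mirroring, a hyperbolic instanton L-space knot of genus 4. Their genus bound comes from the branched double cover, and needs both the coefficient field and the determinant hypothesis.

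In this paper we drop both hypotheses and eliminate the genus-4 case. In doing so we determine all of the five-dimensional bigraded vector spaces that arise as the reduced Khovanov homology of a knot. We write bidegrees as $(h,q)$, with the homological grading first.

\begin{theorem}\label{thm:main}
Let $K$ be a knot such that $\dim\Khr(K;\F)=5$ for some field $\F$. Then up to mirroring, one of the following holds:
\begin{itemize}
\item $K$ is the figure eight knot.
\item $K=T(2,5)$.
\item $K$ is an instanton L-space knot of genus $3$, with $\Delta_K(t)=\Delta_{T(3,4)}(t)$, and $\Khr(K;\F)\cong\Khr(T(3,4);\F)$ is supported in bidegrees
\[ (0,6),\ (2,10),\ (3,12),\ (4,12),\ (5,16). \]
\end{itemize}
\end{theorem}

The knots in the third case have determinant 3, so we immediately obtain the following.

\begin{theorem}\label{thm:det5}
For any field $\F$, the only knots with $\dim\Khr(K;\F)=5$ and $\det(K)\neq3$ are the figure eight and $T(\pm2,5)$.
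\end{theorem}

One expects $T(3,4)$ to be the only knot in the third case, but we do not prove this. In characteristic 2 we can at least exclude satellites.

\begin{theorem}\label{thm:hyperbolic}
If $\dim\Khr(K;\Z/2\Z)=5$ and $\det(K)=3$, then $K$ is either $T(\pm3,4)$ or hyperbolic.
\end{theorem}

The instanton arguments of \cite{bs} leave open knots of Alexander polynomial 1, as well as L-space knots of every genus. We handle these using a general constraint on Khovanov homology. Let $S=\C[u,v]$, where $u$ and $v$ have bidegrees $(0,-2)$ and $(-2,-6)$. Let $s(K)$ be Rasmussen's invariant \cite{rasmussen-s}, and let $\ell(K)$ be the difference between the largest and smallest homological gradings of $\Khr(K;\C)$.

\begin{theorem}\label{thm:structure}
For every knot $K$, the module $M=\Khr(K;\C)\otimes S$ has an $S$-linear differential $D$ of bidegree $(1,0)$, with matrix entries in $(u,v)$, such that:
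\begin{enumerate}
\item $H(M/v)$ modulo torsion is $\C[u]$, generated in bidegree $(0,s(K))$.
\item $H(M/(v-1))\cong\C[u]$.
\item $v\cdot\partial_uD$ is null-homotopic.
\item For each $m\geq2$, the map $u^{2m-2}\cdot\partial_vD$ is homotopic to $v^{m-1}\theta_m$, for some chain map $\theta_m$ of homological degree $2m+1$. In particular, it is null-homotopic if $\ell(K)\leq2m$.
\end{enumerate}
\end{theorem}

Here the derivatives of $D$ are taken entrywise in a homogeneous basis. They are called null-homotopic if they have the form $DE-ED$, with $E$ an $S$-linear map of even homological degree.

\begin{remark}
The variable $u$ records Lee's deformation \cite{lee}, and $v$ records Rasmussen's $E(-1)$ spectral sequence \cite{rasmussen-diff}. A filtered complex with properties (1) and (2) was studied by Ballinger \cite{ballinger}. The homotopy in (3) is a version of the tautological class of Gorsky, Hogancamp, and Mellit \cite{ghm}; see also \cite{sano}. The new assertion is (4). Its proof uses Khovanov and Rozansky's Witt algebra action \cite{kr-witt} and the derived trace of Soergel bimodules computed by Gorsky, Hogancamp, and Wedrich \cite{ghw}. It was suggested by the expected connections between link homology, Hilbert schemes, and Hamiltonian vector fields \cite{gnr,gm}, but does not rely on them.
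\end{remark}

In Section~\ref{sec:five} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:structure}, which we then prove in Section~\ref{sec:deformation}. Section~\ref{sec:genus3} contains the proof of Theorem~\ref{thm:hyperbolic}.

\section{The five-dimensional Khovanov homologies}\label{sec:five}

We first collect the known results that we need. Let $a_2(K)=\frac12\Delta_K''(1)$ and $\zeta=e^{\pi\sqrt{-1}/3}$. The Jones polynomial $V_K(t)=\sum(-1)^ht^{q/2}\dim\Khr^{h,q}(K)$ satisfies
\begin{equation}\label{eq:jones}
V_K(1)=1,\qquad V_K'(1)=0,\qquad V_K''(1)=-6a_2(K),\qquad V_K(\sqrt{-1})=\pm1,
\end{equation}
see \cite{murakami,lm}. Lickorish and Millett \cite{lm} proved that $|V_K(\zeta)|^2$ is the order of $H_1(\Sigma_2(K);\Z/3\Z)$, where $\Sigma_2(K)$ is the branched double cover. Thus
\begin{equation}\label{eq:lm}
|V_K(\zeta)|^2\text{ is a power of $3$ which divides }V_K(-1).
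\end{equation}

\begin{proposition}[\cite{bs}]\label{prop:instanton}
Suppose that $\dim\Khr(K;\Q)=5$ and that $K$ is not the figure eight. Then either $\Delta_K(t)=1$, or up to mirroring $K$ is an instanton L-space knot of genus $g\geq2$, with $s(K)=2g$ and
\[ \Delta_K(t)=t^g-t^{g-1}+1-t^{1-g}+t^{-g}. \]
In particular,
\begin{equation}\label{eq:star}
a_2(K)=0\qquad\text{or}\qquad a_2(K)=|s(K)|-1\geq3.
\end{equation}
\end{proposition}

\begin{proof}
This combines \cite[Propositions~2.3--2.5]{bs} with the fact that the nonzero coefficients of the Alexander polynomial of an instanton L-space knot alternate in sign \cite[Theorem~1.9]{li-ye}. In the second case we have $a_2(K)=g^2-(g-1)^2=2g-1$.
\end{proof}

We will apply Theorem~\ref{thm:structure} through the next lemma. Note that every homogeneous element of $S$ is a scalar multiple of a monomial.

\begin{lemma}\label{lem:ideal}
Let $I\subsetneq S$ be a monomial ideal of finite codimension which is preserved by $v\partial_u$. Then its minimal generators are
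\[ u^{n_0},\ u^{n_1}v,\ \dots,\ u^{n_r}v^r \]
for some $n_0>n_1>\dots>n_r=0$. If $I$ is also preserved by $u^{2m-2}\partial_v$, then $n_j-n_{j+1}\leq2m-2$ for all $j$.
\end{lemma}

\begin{proof}
Let $n_j$ be the least integer with $u^{n_j}v^j\in I$. If $n_j>0$, then applying $v\partial_u$ to this monomial shows that $n_{j+1}<n_j$. Applying $u^{2m-2}\partial_v$ to $u^{n_{j+1}}v^{j+1}$ gives the last claim.
\end{proof}

\begin{proposition}\label{prop:gradings}
Suppose that $\dim\Khr(K;\Q)=5$ and that $K$ is not the figure eight. Then up to mirroring, $s(K)=2g$ and $a_2(K)=2g-1$ for some $g\in\{2,3\}$, and $\Khr(K;\Q)$ is supported in bidegrees
\[ (0,2g),\ (2,2g+4),\ (3,2g+6),\ (4,12),\ (5,2g+10). \]
\end{proposition}

\begin{proof}
Let $(M,D)$ be as in Theorem~\ref{thm:structure}. Its dual satisfies that theorem for the mirror of $K$, so we are free to dualize. Set $\sigma=s(K)/2$, and write $|z|=(h,q/2)$ when $z$ has bidegree $(h,q)$. If $Dz$ has a term $u^av^jz'$, then
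\begin{equation}\label{eq:arrow}
|z'|=|z|+(2j+1,\ a+3j).
\end{equation}

Since $V_K(1)=1$, the summands $M_0$ and $M_1$ of even and odd homological grading have ranks 3 and 2. Let $P:M_1\to M_0$ and $Q:M_0\to M_1$ be the components of $D$. By properties (1) and (2) and homogeneity, the specialization of $M$ at any point of $\C^2\setminus\{0\}$ has one-dimensional homology. The ranks of $P$ and $Q$ therefore sum to 2 at every such point, so by semicontinuity each is constant on $\C^2\setminus\{0\}$. Up to duality they are $(0,2)$ or $(1,1)$.

If they are $(1,1)$, then since $S$ is a UFD we can write
\[ Py=\alpha(y)\,p,\qquad Qz=\rho(z)\,\beta \]
for homogeneous elements $p\in M_0$, $\beta\in M_1$, $\alpha\in M_1^*$, and $\rho\in M_0^*$, none of which vanishes at any point of $\C^2\setminus\{0\}$. We have $\alpha(\beta)=0$.

Let $\dd$ be either $v\partial_u$, or $u^{2m-2}\partial_v$ where $m\geq2$ and $\ell(K)\leq2m$. Then $\dd D=DE-ED$ for some even $E$, so $\dd$ preserves the ideal of $2\times2$ minors of $Q$. In the $(1,1)$ case it also preserves the ideal generated by the entries of any one of $p,\beta,\alpha,\rho$. Indeed, $\dd+E$ commutes with $D$, so it preserves the saturation $Sp$ of the image of $P$, and thus $\dd p\in Sp-Ep$. The same argument applies to $Q$ and to the transposes of $P$ and $Q$. Lemma~\ref{lem:ideal} therefore applies to each of these ideals, whenever it is proper.

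\medskip\noindent\textbf{Case 1: The ranks are $(0,2)$.}
By the Hilbert--Burch theorem, the dual of $M$ is a minimal free resolution of the ideal of $2\times2$ minors of $Q$. This ideal has three minimal generators, so it is $(u^{a+b},u^bv,v^2)$ for some $a,b\geq1$. Hence in some basis
\[ Dz_0=vy_1,\qquad Dz_1=vy_2-u^ay_1,\qquad Dz_2=-u^by_2. \]
Property (1) says that $|z_0|=(0,\sigma)$, and then \eqref{eq:arrow} gives
\begin{align*}
|z_1|&=(2,\sigma+3-a), & |y_1|&=(3,\sigma+3),\\
|z_2|&=(4,\sigma+6-a-b), & |y_2|&=(5,\sigma+6-a).
\end{align*}
From \eqref{eq:jones} we find $\sigma=a+b$ and $a_2(K)=a+2b$, so \eqref{eq:star} forces $a=1$. The bidegrees are thus as claimed, with $g=b+1\geq2$.

Since $\ell(K)=5$, Lemma~\ref{lem:ideal} with $m=3$ says that $b\leq4$, or equivalently $g\leq5$. We also have
\[ V_K(t)=t^6+t^g(1+t^2)(1-t^3),\qquad V_K(\zeta)=1+2\zeta^{g+1}. \]
If $g=4$ then $|V_K(\zeta)|^2=7$, and if $g=5$ then $|V_K(\zeta)|^2=9$ while $V_K(-1)=-3$. Both contradict \eqref{eq:lm}, so $g$ is 2 or 3. It remains to show that the other cases do not occur.

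\medskip\noindent\textbf{Case 2: The ranks are $(1,1)$, and no entry of $\alpha$ is a unit.}
We can arrange that $\alpha(y_1)=u^a$, $\alpha(y_2)=v$, and $\beta=vy_1-u^ay_2$, with $a\geq1$. Every nonzero entry of $D$ strictly raises the homological grading of a basis element, so $p$ and $\rho$ are supported on disjoint subsets of a homogeneous basis of $M_0$. One of them therefore has a single nonzero entry, which must be a unit. Up to duality we have $p=z_1$ and $\rho(z_1)=0$.

If $\rho$ has a unit entry, we may take $\rho(z_2)=1$ and $\rho(z_0)=0$. Then
\[ V_K(t)=t^\sigma+t^e(1-t^a)(1-t^3) \]
for some $e$. This gives $\sigma=0$ and $a_2(K)=-a$, contradicting \eqref{eq:star}.

Otherwise we may take $\rho(z_2)=u^c$ and $\rho(z_0)=v$, with $c\geq1$. Then $|z_0|=(0,\sigma)$, and
\begin{align*}
|z_2|&=(2,\sigma+3-c), & |y_2|&=(3,\sigma+3+a),\\
|z_1|&=(6,\sigma+6+a), & |y_1|&=(5,\sigma+6).
\end{align*}
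We find $\sigma=c$ and $a_2(K)=c-a$, so $a=c$ by \eqref{eq:star}, and
\[ V_K(t)=t^3+t^c(1-t^6)-t^{2c+3}(1-t^3). \]
Since $\ell(K)=6$, Lemma~\ref{lem:ideal} says that $c\leq4$. Now $|V_K(\zeta)|^2=|2\zeta^{2c}-1|^2$ equals 7 unless $c=3$, in which case $V_K(\sqrt{-1})=1-4\sqrt{-1}$. Neither is possible.

\medskip\noindent\textbf{Case 3: The ranks are $(1,1)$, and some entry of $\alpha$ is a unit.}
Here we can arrange that $Dy_1=p$, that $Dy_2=0$, and that $Dz=\rho(z)y_2$ for $z\in M_0$. The entries of $p$ generate a proper ideal; let $u^l$ and $v^i$ be the pure powers among its minimal generators. Define $u^k$ and $v^j$ in the same way using $\rho$. Then $i,j\in\{1,2\}$ by Lemma~\ref{lem:ideal}.

There are homogeneous bases $z_0,z_1,z_2$ of $M_0/v$ and $z_0',z_1',z_2'$ of $M_0/u$ in which the only nonzero differentials are
\[ Dy_1=u^lz_2,\quad Dz_1=u^ky_2\qquad\text{and}\qquad Dy_1=v^iz_2',\quad Dz_1'=v^jy_2 \]
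respectively. The two bases have the same multiset of bidegrees, so one of $|z_1|,|z_2|$ equals one of $|z_1'|,|z_2'|$. By \eqref{eq:arrow} the only possibilities are $|z_1|=|z_2'|$ and $|z_2|=|z_1'|$. These are exchanged by duality, so we assume the first. If the second holds as well, then
\[ V_K(t)=t^\sigma-t^e(1-t^k)(1-t^{3i}) \]
for some $e$, so $\sigma=0$ and $a_2(K)=ik$, contradicting \eqref{eq:star}. Thus $|z_1'|=|z_0|=(0,\sigma)$, and
\begin{align*}
|y_2|&=(2j+1,\ \sigma+3j), & |y_1|&=(2j-2i-1,\ \sigma+3j-3i-k),\\
|z_1|&=(2j,\ \sigma+3j-k), & |z_2|&=(2j-2i,\ \sigma+3j-3i-k+l).
\end{align*}
It follows that $\sigma=k-l$ and $a_2(K)=j\sigma+il$. Moreover, the entries of $p$ are scalar multiples of $u^kv^{i-j}$, $v^i$, $u^l$, and those of $\rho$ are scalar multiples of $v^j$, $u^k$, $u^{k-l}v^i$. An entry is zero if one of its exponents is negative.

If $i=j=1$, then $\ell(K)=4$, so $k,l\leq2$ by Lemma~\ref{lem:ideal}. Then $|\sigma|\leq1$ and $a_2(K)=k\neq0$, contradicting \eqref{eq:star}.

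If $j=2$, then Lemma~\ref{lem:ideal} applied to $\rho$ gives $i=1$ and $k>l$. Then $a_2(K)>2\sigma>0$, again contradicting \eqref{eq:star}.

Finally, if $i=2$, then Lemma~\ref{lem:ideal} applied to $p$ gives $j=1$ and $k<l$, and also $l-k\leq4$ because $\ell(K)=6$. Now \eqref{eq:star} reads $k+l=2(l-k)-1$, so $(k,l)=(1,4)$ and
\[ V_K(t)=-1+t^{-1}+2t^{-3}-t^{-7}. \]
But then $V_K(\zeta)=V_K(-1)=-3$, contradicting \eqref{eq:lm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Lemma~2.2]{bs} we have $\dim\Khr(K;\Q)=5$, so $\Khr(K;\F)$ and $\Khr(K;\Q)$ have the same dimension in each bidegree by the universal coefficient theorem. Suppose that $K$ is not the figure eight, and mirror it as in Proposition~\ref{prop:gradings}. Since $a_2(K)\neq0$, Proposition~\ref{prop:instanton} says that $K$ is an instanton L-space knot of genus $g\in\{2,3\}$ and determines $\Delta_K(t)$. If $g=3$ we are done. If $g=2$ then $\Khr(K)$ lies on the diagonal $q/2-h=2$, so $K=T(2,5)$ by \cite[Theorem~1.2]{bs}.
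\end{proof}

\begin{remark}
The polynomial $t^6+t^g(1+t^2)(1-t^3)$ is consistent with \eqref{eq:jones} and \eqref{eq:lm} whenever $g\equiv1,2,3\pmod6$. It is property (4) of Theorem~\ref{thm:structure} that makes the problem finite.
\end{remark}

\section{Deformations of the Khovanov complex}\label{sec:deformation}

We now prove Theorem~\ref{thm:structure}. The complex $M$ comes from the Khovanov--Rozansky construction with potential
\[ W(x)=\tfrac13x^3-\lambda x,\qquad f(x)=W'(x)=x^2-\lambda, \]
over $\Bbbk=\C[\lambda]$. For property (4) we consider the first-order effect of adding $f^m$ to $W'$. After a change of coordinates this amounts to rescaling $W$, or equivalently $v$. On the other hand, we will show that up to homotopy it only affects differentials of length greater than $2m$.

\subsection{Twisted Hochschild complexes}

Let $R=\Bbbk[x_1,\dots,x_n]$ and $A=R^{S_n}$, with $\deg x_i=2$ and $\deg\lambda=4$. We write $x_i$ and $x_i'$ for the left and right actions on an $R$-bimodule. Let $B_i=R\otimes_{R^{(i\ i+1)}}R$. An $n$-strand braid word has a Rouquier complex $(T,d_T)$, the tensor product over its crossings of the complexes
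\[ B_i\xrightarrow{\ 1\mapsto1\ }R\qquad\text{and}\qquad R\xrightarrow{\ 1\mapsto x_i-x_{i+1}'\ }B_i. \]
Here $R$ has homological grading $h=0$, and degrees are shifted so that $\deg d_T=0$. Each term of $T$ is a sum of Bott--Samelson bimodules $B=B_{i_1}\otimes_R\dots\otimes_RB_{i_k}$. Such a $B$ is a commutative ring, generated by variables $x_e$ for the thin edges of the corresponding resolution of the braid. We let $u$ act on $T$ as $x_1'$.

Write $\CC(R;B)$ for the normalized Hochschild complex over $\Bbbk$. It is spanned by chains $(z|g_1|\dots|g_a)$ of Hochschild degree $a$, and has differential $b$. Since $A$ acts centrally, the shuffle product makes it a dg module over the graded commutative dg algebra $\CC(A)=\CC(A;A)$; see \cite[\S4.2]{loday}. We write $dg=(1|g)$, and set
\[ \omega=d\Big(\sum_iW(x_i)\Big)\in\CC_1(A). \]
Then $b\omega=0$ and $\omega^2=0$.

We also need a larger complex. Let $\cS$ be the category of Soergel bimodules, with morphisms of all degrees and with scalars extended to $\Bbbk$. Let $\CC(\cS;B)$ be its normalized Hochschild complex with coefficients in $(X,Y)\mapsto\Hom(X,Y\otimes_RB)$. Left multiplication makes $\cS$ an $R$-linear category, so $\CC(\cS;B)$ is a dg module over all of $\CC(R)$. We define
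\[ \cF(B)=\Big(\prod_a\CC_a(R;B),\ b+\omega\Big),\qquad \cG(B)=\Big(\prod_a\CC_a(\cS;B),\ b+\omega\Big). \]
Applying these to $T$ gives complexes $\cF(T)$ and $\cG(T)$, filtered by $h$, with differential $D=b+\omega+d_T$. We use the usual signs, so that the three terms anticommute. Each has degree 3 for the grading $\deg-3a+3h$, and the products are taken separately in each such grading. Parity will always mean that of $a+h$.

\begin{lemma}\label{lem:projection}
There are $\CC(A)$-linear chain maps
\[ \CC(R;B)\xrightarrow{\ \ind\ }\CC(\cS;B)\xrightarrow{\ \res\ }\CC(R;B), \]
natural in $B$, and a chain map $\tr:\CC(R)\to\CC(A)$, such that
\[ \res(\eta\cdot\ind z)=\tr(\eta)\cdot z\qquad\text{for all }\eta\in\CC(R). \]
Moreover $\tr(1)=n!$ and $\tr(dg)=d(\tr_{R/A}g)$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis of each object of $\cS$ as a right $R$-module. Then morphisms become matrices over $R$, and elements of $\Hom(X,Y\otimes_RB)$ become matrices over $B$. We let $\res$ be the generalized trace \cite[\S1.2]{loday},
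\[ (z|g_1|\dots|g_a)\mapsto\sum\big(z_{i_0i_1}|(g_1)_{i_1i_2}|\dots|(g_a)_{i_ai_0}\big). \]
Define $\tr$ by the same formula, using a homogeneous basis $\{e_i\}$ of $R$ over $A$.

For the object $X=R\otimes_AR$ we use the basis $\{e_i\otimes1\}$. The map $\ind$ sends $g\in R$ to right multiplication by $g$ on $X$, and $z\in B$ to the map $x\otimes y\mapsto x\otimes zy$ from $X$ to $X\otimes_RB=R\otimes_AB$. These have matrices $g\cdot\mathrm{Id}$ and $z\cdot\mathrm{Id}$, while left multiplication by $g$ is given by its matrix over $A$. The formulas follow.
\end{proof}

We compute the homology of these complexes with the following observation.

\begin{lemma}\label{lem:staircase}
Let $X=\bigoplus_{j\geq j_0}X_j$ have anticommuting differentials $b$ and $\omega$ of degrees $-1$ and $1$, and write $H_j=H_j(X,b)$. Suppose that $H_j=0$ for $j>n$, and that $(H_*,\omega)$ is exact in degrees less than $n$. Call $z\in\prod X_j$ \emph{normal} if $z_j=0$ for $j<n$ and $bz_n=0$, and let $[z]$ be the class of $z_n$ in $H_n/\omega H_{n-1}$. Then every class in $H(\prod X_j,b+\omega)$ has a normal representative, and $z\mapsto[z]$ identifies this homology with $H_n/\omega H_{n-1}$. A normal cycle with $[z]=0$ bounds a chain supported in degrees $\geq n-1$.
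\end{lemma}

\begin{proof}
If $z_j$ is the lowest term of a cycle $z$, then $bz_j=0$ and $\omega z_j$ is $b$-exact. If $j\neq n$, or if $j=n$ and $[z]=0$, then $z_j=\omega y_{j-1}+by_{j+1}$ with $by_{j-1}=0$. Subtracting the boundary of $y_{j-1}+y_{j+1}$ increases $j$, and this process converges in the product. The same process removes the terms of degree less than $n-1$ from any chain whose boundary is normal, so normal boundaries satisfy $[z]=0$. Finally, a $b$-cycle in $X_n$ extends term by term to a normal cycle, since $H_j=0$ for $j>n$.
\end{proof}

\begin{lemma}\label{lem:vertex}
For each Bott--Samelson bimodule $B$, Lemma~\ref{lem:staircase} applies to $\cG(B)$ and to $\cF(B)$. Both have homology that is free of finite rank over $\Bbbk$, and $f(x_1)\in\CC_0(R)$ annihilates $H(\cG(B))$.
\end{lemma}

\begin{proof}
The complex $\CC(\cS;B)$ is the morphism complex from $\operatorname{Tr}(R)$ to $\operatorname{Tr}(B)$ in the derived horizontal trace of $\cS$. We use two facts about this category. First, the endomorphism algebra of $\operatorname{Tr}(R)$ has homology $\HH_*(R)\rtimes S_n$ \cite[Theorem~1.3]{ghw}. Second, $\operatorname{Tr}(B)$ is up to homotopy a retract of a finite sum of copies of $\operatorname{Tr}(R)$, shifted in the polynomial degree; this is shown in the proof of \cite[Theorem~8.1]{ghw}, following \cite{gw}.

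It follows that $\HH_*(\cS;B)$ is a summand of a finitely generated free module over $\HH_*(R)=\Omega^*_{R/\Bbbk}$, with generators in Hochschild degree 0. On $\Omega^*_{R/\Bbbk}$, multiplication by $\omega=\sum f(x_i)\,dx_i$ is the Koszul differential of a regular sequence. Its only homology is $R/(f(x_1),\dots,f(x_n))$, in degree $n$. This proves the claims about $\cG(B)$, and those about $\cF(B)$ follow from $\res\circ\ind=n!$.
\end{proof}

Write $\cH(B)=H(\cF(B))$. This is a quotient of
\[ \HH_n(R;B)=Z(B)\,dx_1\cdots dx_n, \]
where $Z(B)\subset B$ is the annihilator of all of the $x_i-x_i'$. Let $J\subset B$ be the ideal generated by the $x_i-x_i'$, by $f(x_e)$ for each thin edge $e$, and by $x_e+x_{e'}$ whenever $e$ and $e'$ are the two inputs of a wide edge.

\begin{lemma}\label{lem:lee}
The quotient $\cH(B)$ is a $B$-module annihilated by $J$. The complex $(\cH(T),d_T)$ is the Khovanov complex of the braid closure, or of its mirror according to conventions, for the Frobenius algebra $\Bbbk[X]/(X^2-\lambda)$. Here $q=-\deg$ up to a shift, and $u$ acts as $\pm X$ on a marked circle.
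\end{lemma}

\begin{proof}
This is the standard comparison with $\mathfrak{sl}_2$ homology. The Koszul matrix factorization of the closed resolution \cite{kr} has differential $d_++d_-$, in the notation of \cite{rasmussen-diff}. Its $d_+$-homology is $\HH_*(R;B)$, and the edge maps induce $d_T$ \cite{khovanov-soergel}. On this homology $d_-$ is multiplication by the Koszul cycle with components $\pm(W(x_i)-W(x_i'))/(x_i-x_i')$, which represents $\pm\omega$. So by Lemma~\ref{lem:staircase} the factorization has homology $\cH(B)$. The entries of a Koszul factorization annihilate its homology. In this case they generate $J$, since in terms of elementary symmetric polynomials we have
\[ W(x)+W(y)=\tfrac13e_1^3-e_1e_2-\lambda e_1. \]

At $\lambda=0$ we recover the $\mathfrak{sl}_2$ complex, which is Khovanov's complex \cite{kr,hughes}. As $\cH(B)$ is $\Bbbk$-free and annihilated by $J$, it is then free of rank one over a tensor product of copies of $\Bbbk[X]/(X^2-\lambda)$, one for each circle. The merge and split maps send generators to elements of relative degree 0 and 2, less than $\deg\lambda$, so they are determined by their reductions mod $\lambda$. Compare \cite[\S3]{ballinger}.
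\end{proof}

\subsection{A finite model}

From now on we fix a braid for which $L=\cH(T)$ is the complex of our knot $K$. Then $L$ is free of finite rank over $\C[u]$, with $\lambda=u^2$, and $L/u$ is the reduced Khovanov complex. Modulo torsion, $H(L,d_T)$ is $\C[u]$, generated in bidegree $(0,s(K))$ in the reduced normalization \cite{rasmussen-s,khovanov-frobenius}.

We equip $L$ with a new differential $D$ and a filtered $\C[u]$-linear chain map
\[ \psi:L\to\cF(T) \]
which is a quasi-isomorphism on each associated graded piece. These are built by descending induction on $h$. Given a homogeneous basis element $e\in L^h$, choose a normal cycle $z$ representing it. Then $Dz$ is a cycle in filtration $\geq h+1$, so $Dz=\psi(y)+Dz'$ for a cycle $y$ and a chain $z'$, both in filtration $\geq h+1$. We set $\psi(e)=z-z'$ and $De=y$.

By parity and homogeneity, the resulting differential on $L$ is
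\[ D=d_1+d_3+d_5+\cdots, \]
where $d_1=d_T$ and $d_{2j+1}$ has bidegree $(2j+1,6j)$. We write $\dot D=\sum_jj\,d_{2j+1}$.

If $G$ is a $\C$-linear map between any two of our complexes, of parity $|G|$, we set
\[ \delta G=DG-(-1)^{|G|}GD. \]
For $X=L$, $\cF(T)$, or $\cG(T)$, let $\Hom^{\geq j}(L,X)$ be the complex of $\C[u]$-linear maps which raise $h$ by at least $j$. The quotient $\Hom^{\geq j}/\Hom^{\geq j+1}$ has homology
\[ \bigoplus_h\Hom_{\C[u]}\big(L^h,H(\operatorname{gr}^{h+j}X)\big), \]
which by Lemma~\ref{lem:vertex} is supported in parity $j$. We draw two conclusions.

\begin{lemma}\label{lem:lift}
Composition with $\psi$ is a quasi-isomorphism
\[ \Hom^{\geq j}(L,L)\to\Hom^{\geq j}(L,\cF(T)) \]
for every $j$. Moreover, suppose that $G\in\Hom^{\geq2j}(L,X)$ is even, that $\delta G\in\Hom^{\geq2j+2}$, and that the leading term of $G$ is zero in homology. Then $G=G'+\delta H$ with $G'\in\Hom^{\geq2j+2}$ and $H\in\Hom^{\geq2j}$. The leading term of $H$ can be any null-homotopy of the leading term of $G$.
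\end{lemma}

\begin{proof}
The first claim holds because the filtrations are finite. For the second, subtracting $\delta$ of the given null-homotopy moves $G$ into $\Hom^{\geq2j+1}$. Its new leading term is an even cycle in $\Hom^{\geq2j+1}/\Hom^{\geq2j+2}$, hence a boundary, and so it can be removed as well.
\end{proof}

We will use two auxiliary operators on $\cF(T)$, both of which preserve $h$. The first is the derivation $\partial$ that sends every edge variable to 1. It commutes with $b$ and $d_T$, and $[\partial,u]=1$. The second is the contraction
\[ \iota(z|g_1|\dots|g_a)=\Big(z\cdot\frac{\partial g_1}{\partial x_1}\,\Big|\,g_2|\dots|g_a\Big). \]
It commutes with $u$, anticommutes with $b$ and $d_T$, and satisfies
\begin{equation}\label{eq:iota}
\delta\iota=\omega\iota+\iota\omega=f(u)=u^2-\lambda.
\end{equation}

\begin{proposition}\label{prop:first}
We have $H(L,D)\cong\C[u]$, and $\partial_uD$ is a boundary in $\Hom^{\geq-2}(L,L)$.
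\end{proposition}

\begin{proof}
The cohomology of $T$ lies in a single degree, where it is the bimodule $R_\pi$ obtained by twisting $R$ by the permutation $\pi$ of the braid. Since $\pi$ is an $n$-cycle, the Koszul resolution shows that $\HH_a(R;R_\pi)$ is $\Bbbk[u]$ for $a=0,1$ and zero otherwise. For $g\in A$, the class $dg$ acts from $\HH_0$ to $\HH_1$ as multiplication by $\frac{\partial g}{\partial x_1}(u,\dots,u)$. In particular $\omega$ acts as $f(u)$. Lemma~\ref{lem:staircase}, applied to the differentials $b+d_T$ and $\omega$ with the grading $a-h$, now gives
\[ H(L,D)\cong H(\cF(T))\cong\Bbbk[u]/(f(u))=\C[u]. \]

Next, writing $p_k=\sum_ix_i^k$, we compute on $\cF(T)$ that
\[ \delta(\partial+2u\partial_\lambda)=-(dp_2-2u\,dp_1). \]
Let $\End(T)$ be the complex of bimodule endomorphisms of $T$. Since $T$ is invertible up to homotopy, its cohomology is the bimodule $R_\pi$ in degree 0. Thus $\CC(R;\End(T))$ has homology $\HH_*(R;R_\pi)$, in which $dp_2-2u\,dp_1$ is zero by the above. So this cycle is the boundary of some
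\[ \chi\in\bigoplus_{a\geq0}\CC_a(R;\End^{a-2}(T)). \]
The shuffle product with $\chi$ acts on $\cF(T)$, commutes with $\omega$ and $u$, and lowers $h$ by at most 2. Hence $\nabla=\partial+2u\partial_\lambda+\chi$ satisfies $\delta\nabla=0$ and $[\nabla,u]=1$. Letting $\partial_u$ act on $L$ by differentiating coefficients, we conclude that $\nabla\psi-\psi\partial_u$ belongs to $\Hom^{\geq-2}(L,\cF(T))$, and that its boundary is $\psi\circ(\partial_uD)$. Now we apply Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Changing the potential}

Fix $m\geq2$, and let $F(x)=\int_0^xf^m$. There is a nonzero $c\in\Q$ such that the odd polynomial $F-c\lambda^{m-1}W$ vanishes at $\pm\sqrt\lambda$. Its derivative vanishes there as well, so
\[ F-c\lambda^{m-1}W=rf,\qquad r=fr_1, \]
for some odd polynomials $r,r_1\in\Bbbk[x]$.

Let $\xi$ be the $\Bbbk$-linear derivation of $R$ and of each $B_i$ given by $\xi(x_e)=r(x_e)$. It commutes with $B_i\to R$. Following \cite{kr-witt}, we make it commute with $R\to B_i$ by subtracting
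\begin{equation}\label{eq:twist}
\frac{r(x_i)-r(x_{i+1})}{x_i-x_{i+1}}
\end{equation}
from its action on that copy of $B_i$. By the Leibniz rule $\xi$ then acts on $T$ and on $\cF(T)$, commuting with $b$ and $d_T$, and
\begin{equation}\label{eq:xi}
\delta\xi=c\lambda^{m-1}\omega-d\Big(\sum_iF(x_i)\Big),\qquad[\xi,u]=r(u).
\end{equation}

\begin{lemma}\label{lem:scalar}
Let $B$ be one of the Bott--Samelson summands of $T$, and let $z\in\cF(B)$ be normal. Then $[\xi z]=nr'(\sqrt\lambda)\,[z]$ in $\cH(B)$.
\end{lemma}

\begin{proof}
Note that $r'(\sqrt\lambda)\in\Bbbk$, since $r'$ is even. If $z_n$ represents $y\,dx_1\cdots dx_n$ with $y\in Z(B)$, then $\xi z_n$ represents
\[ \Big(\xi y+\sum_ir'(x_i)\,y\Big)dx_1\cdots dx_n. \]
We have $r'(x_i)\equiv r'(\sqrt\lambda)$ mod $J$, so it suffices to show that $\xi y\in Z(B)$ maps to zero in $\cH(B)$. Since $f$ divides $r$, both $r(x_e)$ and \eqref{eq:twist} belong to $J$, and hence $\xi y\in J$.

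Let $\mathfrak m\supset J$ be a maximal ideal of $B$ with $\lambda\notin\mathfrak m$. It labels each thin edge by one of the two square roots of $\lambda$. The inputs $x_e,x_{e'}$ of any wide edge get different labels, as do its outputs $x_o,x_{o'}$. The relation $(x_e-x_o)(x_e-x_{o'})=0$ then shows that in $B_{\mathfrak m}$ each input equals the output with the same label. Strands with the same label never meet at a wide edge, so their order is preserved; and the labels at the two ends of the braid agree. It follows that $x_i=x_i'$ in $B_{\mathfrak m}$ for all $i$. Thus $Z(B)_{\mathfrak m}=B_{\mathfrak m}$, so $\xi y$ lies in $JZ(B)_{\mathfrak m}$ and vanishes in $\cH(B)_{\mathfrak m}$.

Since $\cH(B)$ is annihilated by $J$, the image of $\xi y$ is therefore killed by a power of $\lambda$. But $\cH(B)$ is $\Bbbk$-free, so this image is zero.
\end{proof}

We are now ready for the main step.

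\begin{proposition}\label{prop:second}
The cycle $u^{2m-2}\dot D$ is homologous in $\Hom^{\geq2}(L,L)$ to a cycle in $\Hom^{\geq2m+1}(L,L)$.
\end{proposition}

\begin{proof}
Define an element of $\CC_1(A)$ and an odd chain map $\cG(T)\to\cF(T)$ by
\[ \eta=\frac{\tr\big(f(x_1)^m\,dx_1\big)}{(n-1)!},\qquad\varphi(z)=\frac{\res(dx_1\cdot z)}{(n-1)!}. \]
By Lemma~\ref{lem:projection}, multiplication by $\eta$ on $\cF(T)$ is the composition $\varphi\circ f(x_1)^m\circ\ind$. The cycle $f(x_1)^m\,dx_1$ is homologous to $dF(x_1)$ in $\CC(R)$, so taking traces we can write $d(\sum_iF(x_i))-\eta=b\chi$ for some $\chi\in\CC_2(A)$. Then \eqref{eq:xi} becomes
\begin{equation}\label{eq:step1}
\delta(\xi+\chi)=c\lambda^{m-1}\omega-\eta.
\end{equation}

We first push $\eta\psi$ deep into the filtration. Let $g_0=\ind\circ\psi$. Since $f(x_1)$ annihilates each $H(\cG(B))$, Lemma~\ref{lem:lift} inductively provides even cycles $g_j$ and odd maps $H_j$ in $\Hom^{\geq2j}(L,\cG(T))$ such that
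\[ f(x_1)g_j=g_{j+1}+\delta H_j. \]
By Lemma~\ref{lem:staircase}, we can arrange that the leading term of $H_0$ sends each basis element of $L$ into Hochschild degrees $\geq n-1$. Setting $H=\sum_{j=0}^{m-1}f(x_1)^{m-1-j}H_j$, we have $f(x_1)^mg_0=g_m+\delta H$, and therefore
\begin{equation}\label{eq:step2}
\delta(\varphi H)=\varphi g_m-\eta\psi.
\end{equation}

Next we trade $\omega$ for $\dot D$. Viewing the gradings $a$ and $h$ as operators, we have $\delta(a-h)=D-2\omega$ on $\cF(T)$, and $\delta h=-D-2\dot D$ on $L$. The latter also shows that $\dot D$ is a cycle. Thus $N=(a-h)\psi+\psi h$ satisfies
\begin{equation}\label{eq:step3}
\delta N=-2\omega\psi-2\psi\dot D.
\end{equation}

Let $\kappa=nr'(\sqrt\lambda)+\frac12cn\lambda^{m-1}\in\Bbbk$, and define an even filtered map $L\to\cF(T)$ by
\[ G=(\xi+\chi)\psi-\varphi H+\tfrac12c\lambda^{m-1}N-\kappa\psi-\delta\big(r_1(u)\,\iota\,\partial\,\psi\big). \]
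Only the first and last terms fail to commute with $u$. Their commutators with $u$ are $r(u)\psi$ and $-r(u)\psi$, by \eqref{eq:xi} and \eqref{eq:iota}, so $G$ is $\C[u]$-linear. Combining \eqref{eq:step1}, \eqref{eq:step2}, and \eqref{eq:step3} gives
\begin{equation}\label{eq:deltaG}
\delta G=-c\lambda^{m-1}\psi\dot D-\varphi g_m\ \in\ \Hom^{\geq3}(L,\cF(T)).
\end{equation}

We claim that the leading term of $G$ is zero in homology. Let $e$ be a basis element of $L$, so that the leading term of $\psi(e)$ is a normal cycle $z$. The last term of $G$ contributes a boundary. Each of the others contributes a normal chain, with the following classes.
\begin{itemize}
\item We have $[\xi z]=nr'(\sqrt\lambda)[z]$ by Lemma~\ref{lem:scalar}, and $[\chi z]=0$ since $\chi$ raises $a$ by 2.
\item The leading term of $\varphi H(e)$ is $\res(f(x_1)^{m-1}y)$, where $(n-1)!\,y$ is $dx_1$ times the leading term of $H_0(e)$. The chain $y$ is normal by our choice of $H_0$. Since $m\geq2$, the resulting class is zero by Lemma~\ref{lem:vertex}.
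\item The leading term of $N(e)$ is $az$, whose class is $n[z]$.
\end{itemize}
These cancel against $-\kappa[z]$, proving the claim.

By Lemma~\ref{lem:lift} we can now move $G$ into $\Hom^{\geq2}$ without changing \eqref{eq:deltaG}. Moreover $(\lambda^{m-1}-u^{2m-2})\psi\dot D$ is the boundary of a multiple of $\iota\psi\dot D$, by \eqref{eq:iota}. So $\psi\circ u^{2m-2}\dot D$ is homologous in $\Hom^{\geq2}(L,\cF(T))$ to the odd cycle $-c^{-1}\varphi g_m$, which lies in $\Hom^{\geq2m}$. The first part of Lemma~\ref{lem:lift} transfers this statement to $L$, where an odd map in $\Hom^{\geq2m}$ automatically lies in $\Hom^{\geq2m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Give $L[v]$ the differential $\sum_jv^jd_{2j+1}$, which has bidegree $(1,0)$. Setting $v=0$ recovers $(L,d_T)$ and setting $v=1$ recovers $(L,D)$, so properties (1) and (2) hold for this complex.

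For any $k$, setting $v=1$ identifies the $S$-linear endomorphisms of $L[v]$ of homological degree $k$ with the elements of $\Hom^{\geq k}(L,L)$ of parity $k$. For $k=-1$ this takes $v\,\partial_uD$ to $\partial_uD$, and for $k=3$ it takes $\partial_vD$ to $\dot D$. Hence (3) follows from Proposition~\ref{prop:first}, and the first claim of (4) from Proposition~\ref{prop:second}.

A homogeneous change of basis splits $L[v]$ into a contractible summand and a complex $M$ whose differential vanishes modulo $(u,v)$; necessarily $M/(u,v)\cong\Khr(K;\C)$. Changing basis alters the derivatives of the differential by null-homotopic maps, so $M$ inherits all of these properties. Finally, if $\ell(K)\leq2m$ then $M$ has no nonzero endomorphism of homological degree $2m+1$, because $S$ is supported in nonpositive homological degrees. Thus $\theta_m=0$ in this case.
\end{proof}

\section{The genus-3 case}\label{sec:genus3}

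We finish by ruling out satellites. Here we use knot Floer homology, with coefficients in $\Z/2\Z$.

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
After mirroring, $K$ is as in the third case of Theorem~\ref{thm:main}, so
\[ \Delta_K(t)=(t-1+t^{-1})(t^2-1+t^{-2}),\qquad V_K(t)=t^3+t^5-t^8. \]
The only torus knot with these polynomials is $T(3,4)$, so we must show that $K$ is not a satellite.

Nahm \cite{nahm} constructed a spectral sequence over $\Z/2\Z$ which implies that $\dim\hfk(K)\leq\dim\Khr(K;\Z/2\Z)$. Thus $\hfk(K)$ has a single generator $x_j$ in each Alexander grading $j=0,\pm2,\pm3$. As an instanton L-space knot, $K$ is fibered and strongly quasipositive \cite[Theorem~1.15]{bs-lspace}, so $\tau(K)=3$ \cite{livingston} and $x_3$ has Maslov grading 0. Hedden and Watson \cite[Theorem~7]{hw} proved that if $\tau(K)=g>1$ is the genus of $K$ and $\hfk_{-1}(K,g)=0$, then $\hfk_{-1}(K,g-1)\neq0$. Hence $x_2$ has Maslov grading $-1$. By symmetry $x_{-2}$ and $x_{-3}$ have gradings $-5$ and $-6$, and then $x_0$ has grading $-2$ because the vertical homology is generated by $x_3$. These gradings force the full knot Floer complex to be
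\[ \partial x_2=Ux_3+x_0,\qquad\partial x_{-2}=U^2x_0+x_{-3}, \]
which is that of $T(3,4)$. So $K$ is a Heegaard Floer L-space knot.

Suppose that $K$ is a satellite, with companion $C$ and winding number $w$. The pattern of a satellite L-space knot is a closed braid, by work of Baker and Motegi \cite{bm} together with the gluing theorem of \cite{hrw}, so $w\geq2$. The companion is fibered and $\Delta_C(t^w)$ divides $\Delta_K(t)$, so $C$ is a trefoil and $w=2$. Thus $K$ is a 2-cable of a trefoil.

The cabling formula \cite{morton} now says that, up to a unit and the substitution $t\mapsto t^{-1}$, the polynomial $(1+t)V_K(t)$ differs by a single monomial from the unnormalized 3-dimensional colored Jones polynomial of the trefoil,
\begin{multline*}
(t^{-1}+1+t)(t^2+t^5-t^7+t^8-t^9-t^{10}+t^{11})\\
=t+t^2+t^3+t^4+t^5-t^8-t^9-t^{10}+t^{12}.
\end{multline*}
It therefore has at least eight terms. But $(1+t)(t^3+t^5-t^8)$ has six, a contradiction.
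\end{proof}

\end{document}
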